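\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Fq{\mathbb{F}_q}
\def\Gm{\mathbb{G}_m}
\def\qlb{\overline{\mathbb{Q}}_l}
\def\G{\check{G}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\m{\mathfrak{m}}
\def\O{\mathcal{O}}
\def\N{\mathcal{N}}
\def\K{\mathcal{K}}
\def\hK{\widehat{\mathcal{K}}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\bP{\mathbb{P}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Bun{\mathrm{Bun}}
\def\Eis{\mathrm{Eis}}
\def\MF{\mathrm{MF}}
\def\LS{\mathrm{LS}}
\def\Rep{\mathrm{Rep}}
\def\supp{\mathrm{supp}}
\def\pH{{}^p\!H}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{Canonical bases of automorphic functions and Arthur parameters}
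\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

\paragraph{}Lusztig's canonical basis of a quantum group is made of simple perverse sheaves on moduli spaces of quiver representations (\cite{L1}). In \cite{S1}, Schiffmann proposed to replace quivers by curves. He studied the simple perverse sheaves on moduli of coherent sheaves which Hall convolution produces from constant sheaves in ranks zero and one. In genus zero, and later in genus one (\cite{S2}), he listed these sheaves and proved that they give a basis of a completed spherical Hall algebra. His proofs use the classification of vector bundles, which is not available in higher genus.

In automorphic terms, these sheaves are the summands of the geometric Eisenstein series of the trivial local system. They belong to a larger family, which Laumon singled out as the global analogue of character sheaves (\cite{Lau}). This is the set $\cP$ of simple perverse sheaves with nilpotent singular support on the stack $\Bun_G$ of $G$-bundles over a curve $X$. The two questions raised by \cite{S1} make sense for all of $\cP$ and for every reductive group. How are these sheaves parametrized, and do they give a basis?

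\vspace{.1in}

We answer both questions, for every connected reductive group and in every genus. For a complex curve, we show that \textit{$\cP$ is in bijection with the conjugacy classes of pairs $(\psi,\rho)$, where $\psi:\pi_1(X)\times SL_2\to\G$ is an Arthur parameter and $\rho$ is an irreducible representation of its centralizer} (Theorem~\ref{T:A}). Up to less tempered terms, a Hecke functor acts by tensoring $\rho$ with a representation of the dual group $\G$, and the $SL_2$-weights become cohomological degrees. When $[G,G]$ is simply connected, the summands of spherical Eisenstein series are exactly the sheaves for which $\psi$ is trivial on $\pi_1(X)$. They are therefore indexed by a set which does not depend on the curve.

For a curve over $\Fq$, under the usual restrictions on the characteristic, we show that \textit{the trace functions of the Frobenius-stable elements of $\cP$ form a topological basis of the space of all unramified automorphic functions} (Theorem~\ref{T:B}). This space includes the cusp forms. The two theorems are the analogues for $\Bun_G$ of Lusztig's classification of character sheaves and of his theorem that they give a basis of the class functions.

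\vspace{.1in}

The closest earlier result is due to Yuan (\cite{Yu}). Using restricted geometric Langlands theory, he proved Schiffmann's conjecture that Eisenstein sheaves give a basis of the spherical Hall algebra in any genus. Subject to a conjecture, he also described their Grothendieck group by characteristic cycles. In our terms, his work concerns $GL_n$ and the trivial local system. The whole set $\cP$ was described for $GL_n$ on an elliptic curve by Hennecart (\cite{He}), and its part attached to irreducible local systems is described in \cite{FR} and \cite{GR1}. For $X=\mathbb{P}^1$, Theorem~\ref{T:A} gives a bijection of the kind conjectured by Lusztig and Vogan and constructed by Bezrukavnikov (\cite{L2}, \cite{Be}).

\vspace{.1in}

The proof of Theorem~\ref{T:A} starts from the geometric Langlands equivalence. That equivalence does not say what becomes of the perverse t-structure, and this is the difficulty. We encode the t-structure by its projective objects, which are coherent on the spectral side. The hard Lefschetz theorem bounds their singular supports. We then build explicit projective objects over each nilpotent orbit, and show that the same bound forces the two families to agree. Theorem~\ref{T:B} is deduced from the trace theorem of \cite{A2} by a weight argument in Hochschild homology.

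Several ideas are borrowed. The filtration by nilpotent orbits comes from \cite{AG} and \cite{GLR}, and the reading of Arthur's $SL_2$ as a Lefschetz $SL_2$ is well known (see \cite{Fr}). Our bound is modelled on Lusztig's $a$-function. Silting objects on the nilpotent cone were studied orbit by orbit in \cite{AH}, and the degree estimates of Section~4 are of the type used in \cite{HL}. Weights were used to compute Frobenius-twisted traces in \cite{BCHN}, among other places. We do not treat parabolic structures, and we do not describe the Frobenius-stable sheaves in terms of the labels $(\psi,\rho)$.

\vspace{.1in}

Section~2 states the two theorems and the results on which they rest. Section~3 recalls some homological algebra, and Section~4 analyses the spectral category. Theorem~\ref{T:A} is proved in Sections~5 and~6. Theorem~\ref{T:B} is proved in Section~7, which is independent of Sections~3--6. Section~8 contains examples.

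\vspace{.2in}

\section{Automorphic sheaves and Arthur parameters}

\paragraph{\textbf{2.1. Notations.}} Let $X$ be a smooth connected projective curve of genus $g\geq 0$ with a point $x$, and let $G$ be a connected reductive group. We write $\g$ for the Lie algebra of the dual group $\G$, and $\N\subset\g$ for its nilpotent cone. Representations of algebraic groups are algebraic and finite dimensional. A sheaf on $\Bun_G$ is called \textit{nilpotent} if its singular support lies in the global nilpotent cone. We let $\cP$ be the set of isomorphism classes of nilpotent simple perverse sheaves. The Hecke functor at $x$ attached to $V\in\Rep\,\G$ is written $\mathcal{F}\mapsto V\star\mathcal{F}$.

When $[G,G]$ is simply connected, we let $\Eis^\nu$ be the direct image to $\Bun_G$ of the intersection complex of Drinfeld's compactification $\overline{\Bun}{}_B^{\,\nu}$, for a coweight $\nu$ (see \cite{BG}). A \textit{spherical Eisenstein sheaf} is a simple perverse sheaf of which some shift is a summand of some $\Eis^\nu$.

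\vspace{.1in}

\paragraph{\textbf{2.2. Complex curves.}} Here and in Sections~2.3 and 3--6, the ground field and the coefficient field are $\C$. Put $\pi_1=\pi_1(X,x)$. Let $\mathcal{C}$ be the derived category of nilpotent sheaves on $\Bun_G$, with no finiteness condition on stalks. Let $\LS$ be the derived stack of Betti $\G$-local systems on $X$. We use two known theorems.

\vspace{.05in}

\noindent
\textbf{(GL)} (\cite{GR1}) \textit{There is an equivalence $\mathcal{C}\simeq\mathrm{Ind}\,\mathrm{Coh}_{\mathrm{Nilp}}(\LS)$ which is linear over $\mathrm{QCoh}(\LS)$.}

\vspace{.05in}

Here $\mathrm{Coh}_{\mathrm{Nilp}}$ consists of the bounded coherent complexes with nilpotent singular support (\cite{AG}), and the action on $\mathcal{C}$ is that of \cite{NY}. Thus $V\star-$ becomes the tensor product with the tautological bundle with fibre $V$. Its monodromy as $x$ moves becomes the tautological action of $\pi_1$.

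Invariant functions on $\Hom(\pi_1,\G)$ act on each $\bP\in\cP$ by a character. This character is a conjugacy class of \textit{semisimple} homomorphisms $\pi_1\to\G$, meaning that the Zariski closure of the image is reductive. We call it the \textit{Langlands parameter} of $\bP$.

\vspace{.05in}

\noindent
\textbf{(HL)} \textit{For $\bP'\in\cP$ there is a locally finite decomposition
$$V\star\bP'\simeq\bigoplus_{i\in\Z,\;\bP\in\cP}\bP[-i]^{\oplus n^i_V(\bP',\bP)}.$$
There is a natural transformation $\eta:V\star-\to V\star-[2]$ of functors on $\mathcal{C}$ such that $\eta^k:\pH^{-k}(V\star\bP')\to\pH^k(V\star\bP')$ is invertible for all $\bP'\in\cP$ and $k\geq 0$.}

\vspace{.05in}

This is the decomposition theorem and the relative hard Lefschetz theorem for semisimple perverse sheaves (\cite{Mo}), applied to the Hecke correspondence. The map $\eta$ is the Chern class of a relatively ample line bundle. Semisimplicity and the Lefschetz isomorphisms are checked on quasi-compact open substacks, and the splitting follows by Deligne's usual argument.

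\vspace{.1in}

\paragraph{\textbf{2.3. The classification.}} An \textit{Arthur parameter} is a pair $\psi=(\sigma,\phi)$ of homomorphisms $\sigma:\pi_1\to\G$ and $\phi:SL_2\to\G$ with commuting images, where $\sigma$ is semisimple and $\phi$ is algebraic. Its centralizer $Z_\psi\subset\G$ is reductive, and possibly disconnected. Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of $\phi$, and let $O=O_\psi$ be the orbit of $e$.

For $V\in\Rep\,\G$, the eigenspaces $V_j$ of $h$ are representations of $Z_\psi$. We put
$$a_O(V)=\max\{j\;|\;V_j\neq 0\}=\max\{j\;|\;e^jV\neq 0\}.$$
Then $a_O(V\otimes V')=a_O(V)+a_O(V')$ and $a_O(V^*)=a_O(V)$. If $V$ is irreducible of highest weight $\lambda$, then $a_O(V)=\langle\lambda,h_O\rangle$, where $h_O$ is the dominant conjugate of $h$. Hence the function $a_O$ determines $O$. We write $O\prec O'$ if $O\neq O'$ and $a_O\leq a_{O'}$.

\begin{theo}\label{T:A}
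Consider the $\G$-conjugacy classes of pairs $(\psi,\rho)$, where $\psi=(\sigma,\phi)$ is an Arthur parameter and $\rho$ is an irreducible representation of $Z_\psi$. There is a bijection $(\psi,\rho)\mapsto\bP_{\psi,\rho}$ from this set onto $\cP$ with the following properties.
\begin{enumerate}
\item[i)] The Langlands parameter of $\bP_{\psi,\rho}$ is $\sigma$.
\item[ii)] Extend the notation additively to reducible $\rho$. For all $V\in\Rep\,\G$ we have
$$V\star\bP_{\psi,\rho}\simeq\bigoplus_j\bP_{\psi,V_j\otimes\rho}[-j]\;\oplus\;\mathbb{R},$$
where $\mathbb{R}$ is a locally finite sum of shifts of sheaves $\bP_{\psi',\rho'}$ with $O_{\psi'}\succ O_\psi$.
\item[iii)] Assume that $[G,G]$ is simply connected. Then $\bP_{\psi,\rho}$ is a spherical Eisenstein sheaf if and only if $\sigma$ is trivial.
\end{enumerate}
\end{theo}

\vspace{.1in}

\paragraph{\textbf{2.4. The canonical basis.}} Here and in Section~7 the ground field is $\overline{\mathbb{F}}_q$, the curve $X$ is defined over $\Fq$, the group $G$ is split, and the coefficients are $\qlb$. We make the assumptions on the characteristic of \cite{A1}, 14.4.1 and D.1.1.

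Let $\Phi$ be the direct image by the Frobenius of $\Bun_G$, and let $\cP^\Phi$ be the set of $\bP\in\cP$ with $\Phi\bP\simeq\bP$. Choosing such an isomorphism gives a trace function $\mathbf{b}_{\bP}:\Bun_G(\Fq)\to\qlb$, well defined up to a nonzero scalar.

Call an open substack $j:\U\to\Bun_G$ \textit{admissible} if it is quasi-compact, is defined over $\Fq$, and $j_!$ preserves nilpotent sheaves. By \cite{A1}, Theorem~14.1.5, $\Bun_G$ is a filtered union of admissible substacks, namely of large Harder-Narasimhan truncations. We put $\cP^\Phi_\U=\{\bP\in\cP^\Phi\;|\;j^*\bP\neq 0\}$.

\begin{theo}\label{T:B}
i) For every admissible $\U$, the functions $\mathbf{b}_{\bP}$ with $\bP\in\cP^\Phi_\U$ restrict to a basis of the space of functions on $\U(\Fq)$. In particular $\cP^\Phi_\U$ is finite, and its cardinality is the number of isomorphism classes in $\U(\Fq)$.\\
ii) Every function on $\Bun_G(\Fq)$ has a unique expansion $\sum_{\bP\in\cP^\Phi}c_{\bP}\mathbf{b}_{\bP}$, and all such sums are locally finite. The linear forms $c_{\bP}$ are given by finitely supported functions, and these form a basis of the space of finitely supported automorphic functions.
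\end{theo}

\vspace{.2in}

\section{Silting subcategories}

\paragraph{\textbf{3.1. Minimal complexes.}} We recall some standard facts, for which we refer to \cite{Bo} and \cite{AI}. Let $\K$ be an idempotent complete pretriangulated dg category. We write $\Hom$ for morphisms in its homotopy category, and $\Hom^*$ for the sum over all shifts. A family of objects \textit{generates} $\K$ if no proper thick subcategory contains it. Quotient categories are always idempotent completed.

A full additive subcategory $\T\subset\K$, closed under summands, is \textit{silting} if it generates $\K$ and $\Hom(T,T'[i])=0$ for all $T,T'\in\T$ and $i>0$. In that case $\mathrm{Ind}\,\K$ has a unique t-structure for which the functors $R\Hom(T,-)$ are t-exact. Its heart is the category of $\T$-modules, that is, of linear functors $\T^{op}\to\mathrm{Vect}$.

Assume moreover that $\T$ is linear over a complete local noetherian $\C$-algebra with residue field $\C$, with finitely generated $\Hom$ spaces. Then $\T$ is a Krull-Schmidt category. Let $(Q_b)_{b\in I}$ be its indecomposable objects. The simple objects $S_b$ of the heart are also indexed by $I$, and $\Hom^*(Q_b,S_{b'})=\delta_{b,b'}\C$.

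Every $E\in\K$ is isomorphic to a finite twisted complex $\cdots\to T^i\to T^{i+1}\to\cdots$ of objects of $\T$ whose differentials lie in the radical. We call the $T^i$ the \textit{terms} of $E$. Thus $E$ is an iterated extension of the $T^i[-i]$, and the multiplicity of $Q_b$ in $T^i$ is
$$m^i_b(E)=\dim\Hom(E,S_b[-i]).$$

\begin{lem}\label{L:silt}
The following hold.
\begin{enumerate}
\item[i)] Let $T^c$ be the lowest nonzero term of $E$, and let $T'^{c'}$ be the highest nonzero term of $E'$. Then $\Hom(E,E'[k])=0$ for $k>c'-c$. If $T^c$ and $T'^{c'}$ have a common nonzero summand, then $\Hom(E,E'[c'-c])\neq 0$.
\item[ii)] Let $\Omega$ be an exact functor from $\K$ to the derived category of a semisimple category. Suppose that it sends the $Q_b$ to pairwise nonisomorphic simple objects $\rho_b$ in degree zero, with $\End(\rho_b)=\C$. Then $m^i_b(E)=[H^i\Omega(E):\rho_b]$.
\item[iii)] Let $\K'$ be the thick subcategory generated by the $Q_b$ with $b$ in a subset $I'$. Then the $Q_b$ with $b\notin I'$ are the distinct indecomposable objects of a silting subcategory of $\K/\K'$. For such $b$, the numbers $m_b^i(E)$ are the same in $\K$ and in $\K/\K'$.
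\end{enumerate}
\end{lem}

\noindent
\textit{Proof.} The vanishing in i) is clear. If $Q_b$ is a common summand, the composite
$$E\to T^c[-c]\to Q_b[-c]\to T'^{c'}[-c]\to E'[c'-c]$$
induces a nonzero map on $\Hom(-,S_b[-c])$. In ii), the functor $\Omega$ kills the radical of $\T$, so that $H^i\Omega(E)=\Omega(T^i)$.

For iii) we use \cite{Bo}, Proposition~8.1.1. It says that the image of $\T$ in $\K/\K'$ has no morphisms of positive degree. It also says that its morphisms of degree zero are those of $\T$, modulo the ones which factor through $\T\cap\K'$. Hence the $Q_b$ with $b\notin I'$ remain indecomposable and distinct, and radical maps remain radical.\qed

\vspace{.2in}

\section{The spectral category}

\paragraph{\textbf{4.1. Matrix factorizations.}} Let $r:\G^{2g}\to\G$ be the product of commutators, so that $r^{-1}(1)=\Hom(\pi_1,\G)$. Choose an equivariant map $\ell:\G\to\g$ with $\ell(1)=0$ and $d\ell_1=Id$. For instance, embed $\G$ in some $GL_n$ and project $z-1$ equivariantly to $\g$. There is an invariant function $\kappa$ on $\G$ with $\kappa(1)=1$ which vanishes on $\ell^{-1}(0)\setminus\{1\}$.

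Put $U=\{\kappa\circ r\neq 0\}\subset\G^{2g}$ and $\mu=\ell\circ r:U\to\g$. Then $\LS$ is the quotient by $\G$ of the derived zero locus of $\mu$. Fix an invariant nondegenerate symmetric form on $\g$ and set
$$Y=U\times\g,\qquad W(u,\xi)=(\mu(u),\xi),\qquad A=\O(U)^{\G}.$$
Let $u$ be a point of $\mu^{-1}(0)$, with values in any ring. The cokernel of $d\mu_u$ is $H^2(X,\g_u)$, which is the module of coinvariants by Poincar\'e duality. Hence, as schemes,
\begin{equation}\label{E:crit}
\mathrm{Crit}(W)=\{(u,\xi)\;|\;u\in\Hom(\pi_1,\G),\;u(\pi_1)\text{ fixes }\xi\}.
\end{equation}

The group $\Gamma=\G\times\Gm$ acts on $Y$, with $t\in\Gm$ multiplying $\xi$ by $t^2$. Linear functions of $\xi$ thus have degree two. A \textit{factorization} is a $\Gamma$-equivariant coherent sheaf with a $\G$-equivariant endomorphism $d$ of degree one such that $d^2=W$. Let $\MF(Y)$ be the idempotent completion of the derived category of factorizations. The shift functor is the shift of the grading.

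We use the same notation for other regular schemes over $Y$, acted on by a subgroup of $\Gamma$ which contains $(1,-1)$. This element supplies the parity. The following facts are standard (see \cite{EP}, \cite{Hi}, \cite{To}).
\begin{enumerate}
\item[(M1)] Every factorization is isomorphic to a locally free one $E$. Then $\Hom^*(E,F)$ is the equivariant hypercohomology of the complex $\mathcal{H}om(E,F)$.
\item[(M2)] The support of $E$ is the support of the cohomology of $\mathcal{H}om(E,E)$. It lies in $\mathrm{Crit}(W)$, and consists of the points where the fibre of $E$ is not acyclic. Objects with disjoint supports are orthogonal.
\item[(M3)] The objects supported on a closed invariant subset $Z$ form a category $\MF_Z$, generated by direct images of factorizations on $Z_{red}$. If $Z'\subset Z$ is closed and invariant, then $\MF_Z/\MF_{Z'}$ is the category of objects on the complement of $Z'$ which are supported on $Z\setminus Z'$.
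\item[(M4)] There is an equivalence $\mathrm{Coh}(\LS)\simeq\MF(Y)$, linear over $\mathrm{Perf}(U/\G)$, which takes singular support to support (\cite{To}, Section~2.3).
\end{enumerate}
Let $\K\subset\MF(Y)$ consist of the objects supported on $U\times\N$. By (GL) and (M4) we may identify $\mathcal{C}$ with $\mathrm{Ind}\,\K$, and $V\star-$ with $V\otimes-$. The $\Hom$ spaces of $\K$ are finitely generated $A$-modules.

\vspace{.1in}

\paragraph{\textbf{4.2. A filtration.}} Choose a dominant weight $\lambda$ for which the numbers $\langle\lambda,h_O\rangle$ are pairwise distinct. They define a total order $<$ on nilpotent orbits. Let $V(\lambda)$ be irreducible of highest weight $\lambda$, and put $V_\circ=V(\lambda)\otimes V(\lambda)^*$. The set
\begin{equation}\label{E:NO}
\N_{\leq O}=\bigcup_{O'\leq O}O'=\{\xi\in\N\;|\;\xi^{a_O(V_\circ)+1}V_\circ=0\}
\end{equation}
is closed. Let $\K_{\leq O}$ consist of the objects supported on $U\times\N_{\leq O}$, and define $\N_{<O}$ and $\K_{<O}$ likewise. We put $a_{\leq O}(V)=\max_{O'\leq O}a_{O'}(V)$.

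\begin{lem}\label{L:degree}
For $E\in\K_{\leq O}$ there is a constant $C$ such that $\Hom(E,V\otimes E[j])=0$ for all $V$ and all $j>a_{\leq O}(V)+C$.
\end{lem}

\noindent
\textit{Proof.} Since $Y$ is affine, we have $\Hom^*(E,V\otimes E)=(V\otimes\mathcal{H})^{\G}$, where $\mathcal{H}$ is the cohomology of $\mathcal{H}om(E,E)$. This is a finitely generated graded equivariant module supported on the variety $Z=(\mathrm{Crit}(W)\cap(U\times\N_{\leq O}))_{red}$. It is thus a finite extension of quotients of modules $V'\otimes\O(Z)[-j']$. So it suffices to show that $(V\otimes\O(Z))^{\G}$ vanishes in degrees $j>a_{\leq O}(V)$.

An element of degree $j$ is an equivariant map $s:Z\to V$ with $s(u,t^2\xi)=t^js(u,\xi)$. Let $(u,e)\in Z$, and complete $e$ to a triple $(e,h,f)$. Then
$$s(t^{-h}ut^h,e)=t^{j-h}s(u,e).$$
As $u$ centralizes $e$, the left-hand side has a limit when $t\to\infty$. Hence $s(u,e)$ lies in $\bigoplus_{i\geq j}V_i$, which is zero.\qed

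\vspace{.1in}

\paragraph{\textbf{4.3. Completion.}} Fix a conjugacy class of semisimple homomorphisms $\pi_1\to\G$. Let $\m\subset A$ be its maximal ideal and $\widehat{A}$ the completion at $\m$. A hat denotes base change to $\widehat{A}$. The map $A\to\widehat{A}$ is regular, so this base change preserves the regularity of schemes. We define $\hK_{\leq O}\subset\hK\subset\MF(\widehat{Y})$ by the same support conditions as before. For $E,E'\in\K$ we have
\begin{equation}\label{E:bc}
\Hom(\widehat{E},\widehat{E}')=\Hom(E,E')\otimes_A\widehat{A}.
\end{equation}

For the rest of this section we fix an orbit $O$, with $\phi$ and $(e,h,f)$, and we study $\hK_O=\hK_{\leq O}/\hK_{<O}$. By (M3), it consists of the objects on $Y^\circ=\widehat{U}\times(\g\setminus\N_{<O})$ which are supported on $\widehat{U}\times O$.

Let $R$ be the centralizer of $\phi$. The centralizer $Z(e)$ of $e$ is the semidirect product of $R$ and a unipotent group, whose Lie algebra $\n_e$ has $h$-weights at least $1$. Let $\check{P}\supset Z(e)$ be the parabolic subgroup with Lie algebra $\g_{\geq 0}$.

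The subgroup $\{(t^{-h},t)\}\simeq\Gm$ of $\Gamma$ fixes $e$ and commutes with $R$. \textit{Until the end of this section, $\Gm$ and all degrees refer to this subgroup.} The new degree is the sum of the old degree and the $h$-weight. Thus $W$ still has degree two, $d$ has degree one, and $V_j$ lies in degree $j$. Functions on $\check{P}^{2g}$ have degrees $\leq 0$.

Let $\Psi_O$ be a set of representatives of the $R$-orbits of semisimple homomorphisms $\sigma:\pi_1\to R$ which lie over $\m$. We identify $\sigma$ with $\psi=(\sigma,\phi)$, and we put $y_\psi=(\sigma,e)\in Y^\circ$. Then $\Psi_O$ represents the classes of Arthur parameters over $\m$ with orbit $O$. Let $D=\O(\Hom(\pi_1,Z(e)))\otimes_A\widehat{A}$.

\begin{lem}\label{L:closed}
i) The set $\Psi_O$ is finite. If $F$ is a finitely generated graded $R$-equivariant $D$-module, then each graded piece of $F^R$ is a finitely generated $\widehat{A}$-module.\\
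ii) Every nonempty closed subset of $\mathrm{Spec}\,D$ stable under $R\times\Gm$ meets $\Psi_O$.
\end{lem}

\noindent
\textit{Proof.} The ring $D$ lies in degrees $\leq 0$, and $D_0=\O(\Hom(\pi_1,R))\otimes_A\widehat{A}$. The map $R^{2g}/\!/R\to\G^{2g}/\!/\G$ is finite (\cite{Vi}), so $D_0^R$ is finite over $\widehat{A}$. The closed $R$-orbits in $\Hom(\pi_1,R)$ are the semisimple ones (\cite{Ri}). This gives i).

Let $\mathfrak{a}\subset D$ be a proper stable ideal. The invariants of $D/\mathfrak{a}$ form a nonzero finitely generated $\widehat{A}$-module. By Nakayama's lemma and reductivity, $D/(\mathfrak{a}+\m D)\neq 0$. The spectrum of this ring is a closed stable subscheme of $\Hom(\pi_1,Z(e))$, so it contains a closed orbit of $R\times\Gm$. Such an orbit is the $R$-orbit of an element of $\Psi_O$.\qed

\vspace{.1in}

By (\ref{E:crit}), it follows that every nonempty closed $\Gamma$-stable subset of the critical locus in $\widehat{U}\times O$ contains some $y_\psi$.

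\vspace{.1in}

\paragraph{\textbf{4.4. Standard objects and fibre functors.}} Let $U_e$ be the base change of $U\cap\check{P}^{2g}$ to $\widehat{A}$. We put
$$L=\G\times^{Z(e)}(U_e\times\{e\})\subset Y^\circ.$$
This is a closed regular subscheme. By (\ref{E:crit}), it contains the support of every object of $\hK_O$. The function $W$ vanishes on $L$, because $\O(U_e)$ has no nonzero element of degree two.

A $\Gamma$-equivariant sheaf on $L$ is the same as a graded $Z(e)$-equivariant $\O(U_e)$-module. For $\tau\in\Rep\,R$, placed in degree zero, we let $\cL_\tau\in\hK_O$ be the direct image of $\tau\otimes\O(U_e)$, with $d=0$.

Now fix $\psi\in\Psi_O$ and write $\sigma=(\sigma_1,\ldots,\sigma_{2g})$. Consider the embedding
$$N=(\g_{<0})^{2g}\oplus\mathrm{Ker}(\mathrm{ad}\,f)\longrightarrow Y^\circ,\qquad((v_i),s)\mapsto((\exp(v_i)\sigma_i),e+s).$$
It is equivariant for $Z_\psi\times\Gm$. The weights of $\Gm$ on $N$ are positive, so $N$ contracts to $y_\psi$. This shows that it does land in $Y^\circ$, over $\m$. The weight one part of $N$ is $N_1=(\g_{-1})^{2g}$.

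The Slodowy slice meets $O$ transversally at the single point $e$, and $\g=\g_{<0}\oplus\g_{\geq 0}$. Hence $N$ meets $L$ transversally at the single point $y_\psi$, and
\begin{equation}\label{E:res}
\cL_\tau|_N\simeq\tau\otimes\O_0,
\end{equation}
where $\O_0$ is the skyscraper sheaf at the origin. The function $W|_N$ has degree two and is critical at the origin. It is therefore the pullback of a quadratic form by the projection $p:N\to N_1$.

\begin{lem}\label{L:quad}
This quadratic form is nondegenerate. There is a $Z_\psi$-equivariant isomorphism $N_1\simeq J\oplus J^*$ under which it becomes the natural pairing.
\end{lem}

\noindent
\textit{Proof.} The Hessian of $W$ at $y_\psi$ pairs the tangent vectors to $Y$ of weights $i$ and $2-i$. The weight one part of the tangent space is $N_1\oplus\g_1$. The action of $\g_{-1}$ on $y_\psi$ gives vectors in the kernel of the Hessian. These form a complement to $N_1$ in $N_1\oplus\g_1$, because $\mathrm{ad}\,e:\g_{-1}\to\g_1$ is bijective.

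A vector $(v_i)$ in the kernel of our form thus lies in the kernel of the whole Hessian, which is the tangent space to $\mathrm{Crit}(W)$. By (\ref{E:crit}) we get $[v_i,e]=0$, and so $v_i=0$.

The $R$-module $\g_{-1}\simeq\g_1$ is self-dual. Hence $N_1\simeq J\oplus J^*$ as a representation, with $J=(\g_{-1})^g$. Finally, any two invariant nondegenerate quadratic forms on a complex representation are equivariantly isometric.\qed

\vspace{.1in}

By Kn\"orrer periodicity (\cite{Hi}), restricting to $J$ and taking global sections is an equivalence from $\MF(N_1)$ to $D^b(\Rep\,Z_\psi)$. For $E\in\hK_O$, the object $E|_N$ is supported at the origin. We define
$$\Omega_\psi:\hK_O\to D^b(\Rep\,Z_\psi)$$
by applying this equivalence to $p_*(E|_N)$. Explicitly, if $E$ is locally free then $\Omega_\psi(E)$ is the complex of sections of $E$ on the subspace $J\oplus N_{\geq 2}$, where $W$ vanishes. From (\ref{E:res}) and the definitions we get
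\begin{equation}\label{E:omega}
\Omega_\psi(\cL_\tau)=\tau\otimes\Lambda^\bullet J,\qquad\Omega_\psi(V\otimes E)=\bigoplus_jV_j[-j]\otimes\Omega_\psi(E).
\end{equation}
The first of these lies in degree zero, since the equations of $J$ in $N_1$ have degree one. Moreover,
\begin{equation}\label{E:supp}
\Omega_\psi(E)\neq 0\iff y_\psi\in\supp(E).
\end{equation}
Indeed, if $y_\psi\notin\supp(E)$ then $E|_N=0$. Conversely, the Koszul resolution of the origin in $J\oplus N_{\geq 2}$ exhibits the fibre of $E$ at $y_\psi$ as a finite iterated cone of shifts of the complex $\Omega_\psi(E)$.

\vspace{.1in}

\paragraph{\textbf{4.5. The structure of $\hK_O$.}} We put $\Omega=\bigoplus_{\psi\in\Psi_O}\Omega_\psi$.

\begin{prop}\label{P:stratum}
The summands of the objects $\cL_\tau$ form a silting subcategory $\T_O$ of $\hK_O$, whose $\Hom$ spaces are finitely generated over $\widehat{A}$. Its indecomposable objects $E_{\psi,\rho}$ are indexed by the pairs with $\psi\in\Psi_O$ and $\rho$ an irreducible representation of $Z_\psi$, in such a way that $\Omega(E_{\psi,\rho})=\rho$. If $\psi\neq\psi'$, then $\Hom^*(E_{\psi,\rho},E_{\psi',\rho'})=0$.
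\end{prop}

\noindent
\textit{Proof. Step 1: generation.} By (M3), $\hK_O$ is generated by factorizations on $L$. As $W|_L=0$, each of these is an extension of two with $d=0$, namely $\mathrm{Ker}\,d$ and $\mathrm{Im}\,d$.

The category of graded $Z(e)$-equivariant $\O(U_e)$-modules has finite homological dimension. Each finitely generated object has a resolution by modules $\tau\otimes\O(U_e)$, with $\tau$ a graded representation of $Z(e)$. It is therefore a summand, in the derived category, of a finite complex of such modules. Finally, each such $\tau$ is an iterated extension of shifted representations of $R$. Hence the $\cL_\tau$ generate $\hK_O$.

\vspace{.05in}

\noindent
\textit{Step 2: vanishing.} Let $E$ be a locally free model of $\cL_{\tau'}$, and put
$$K=\Hom_{\O(U_e)}(E|_{U_e\times\{e\}},\tau\otimes\O(U_e)).$$
This is a finitely generated graded projective $\O(U_e)$-module with a differential of degree one. By (M1), we have
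\begin{equation}\label{E:CE}
R\Hom(\cL_{\tau'},\cL_\tau)=\Big(\bigoplus_{k\geq 0}\Lambda^k\n_e^*[-k]\otimes K\Big)^R,
\end{equation}
the right-hand side being the Chevalley-Eilenberg complex. The module $H^*(K)$ is finitely generated, and it is supported on $\mathrm{Spec}\,D$ by (M2). Lemma~\ref{L:closed} i) now shows that the $\Hom$ spaces are finitely generated over $\widehat{A}$.

Since $\O(U_e)$ lies in degrees $\leq 0$, the dg module $K$ is bounded above and cofibrant. So its fibre $K_\sigma$ at $\sigma\in\Psi_O$ is the derived fibre, and
\begin{equation}\label{E:top}
H^{>n}(K)=0\quad\Longrightarrow\quad H^n(K_\sigma)=H^n(K)\otimes\C_\sigma.
\end{equation}
Let $n$ be maximal with $H^n(K)\neq 0$. By Lemma~\ref{L:closed} ii), the support of $H^n(K)$ contains some $\sigma\in\Psi_O$, and then $H^n(K_\sigma)\neq 0$.

On the other hand, $K_\sigma=\Hom(E_{y_\psi},\tau)$. By (\ref{E:res}) and the Koszul resolution, the cohomology of $E_{y_\psi}$ is a subquotient of $\tau'\otimes\bigoplus_k\Lambda^kN^*[k]$. This lies in degrees $\geq 0$, because $N^*$ lies in degrees $\geq 1$. Hence $n\leq 0$.

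Each $\Lambda^k\n_e^*[-k]$ also lies in degrees $\leq 0$, because $\n_e^*$ lies in degrees $\leq -1$. So (\ref{E:CE}) has no cohomology in positive degrees, and $\T_O$ is silting.

\vspace{.05in}

\noindent
\textit{Step 3: $\Omega$ is full on $\T_O$.} By adjunction and (\ref{E:res}), restriction to the spaces $N$ is the composite
$$\Hom(\cL_{\tau'},\cL_\tau)\to H^0(K)^R\to\bigoplus_{\psi}H^0(K_\sigma)^{Z_\psi}=\bigoplus_\psi\Hom_{\MF(N)}(\tau'\otimes\O_0,\tau\otimes\O_0).$$
The first map is onto, since the subcomplex $k\geq 1$ of (\ref{E:CE}) has no cohomology in degree one. The orbits $R\sigma$ are closed and disjoint, so $H^0(K)$ maps onto the sum of its restrictions to them. Taking $R$-invariants and using (\ref{E:top}), we see that the second map is onto.

The functor $p_*$ is also onto on these $\Hom$ spaces, because the direct image by $N_1\subset N$ provides a section. Since Kn\"orrer periodicity is an equivalence, $\Omega$ is full.

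\vspace{.05in}

\noindent
\textit{Step 4: the indecomposable objects.} Let $E\in\T_O$ be indecomposable. Then $\Omega(E)$ lies in degree zero, and it is nonzero by (\ref{E:supp}) and Lemma~\ref{L:closed}. Its endomorphism ring is a quotient of the local ring $\End(E)$. So $\Omega(E)$ is an irreducible representation of a single $Z_\psi$.

If $E'$ is also indecomposable and $\Omega(E)\simeq\Omega(E')$, we lift the isomorphism and its inverse. Both composites are units, so $E\simeq E'$. Every irreducible representation of $Z_\psi$ occurs in the restriction of some $\tau\in\Rep\,R$, and hence in $\Omega(\cL_\tau)$. This gives the indexing.

By (\ref{E:supp}), the support of $E_{\psi,\rho}$ contains no $y_{\psi'}$ other than $y_\psi$. By Lemma~\ref{L:closed}, objects with different $\psi$ have disjoint supports, so they are orthogonal.\qed

\begin{lem}\label{L:pull}
The objects $\widehat{E}$ with $E\in\K_{\leq O}$ generate $\hK_{\leq O}$.
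\end{lem}

\noindent
\textit{Proof.} The scheme $L$ and the sheaves $\cL_\tau$ are defined before base change. Extend $\cL_\tau$ to an equivariant coherent sheaf on the reduced closure of $L$ in $Y$, and take $d=0$. This is an object of $\K_{\leq O}$ whose image in $\hK_O$ is $\cL_\tau$. We conclude by Proposition~\ref{P:stratum} and induction on $O$.\qed

\vspace{.2in}

\section{Proof of Theorem~\ref{T:A} $i)$ and $ii)$}

\paragraph{\textbf{5.1. Projective objects.}} We now bring in the perverse t-structure.

\begin{lem}\label{L:micro}
The perverse t-structure of $\mathcal{C}$ comes from a silting subcategory $\T\subset\K$. The set of simple objects of its heart is $\cP$.
\end{lem}

\noindent
\textit{Proof.} The global nilpotent cone is Lagrangian (\cite{Gi}). Consider the microstalk functors at the general points of its pullbacks to smooth charts of $\Bun_G$. They commute with limits and colimits, and they are jointly conservative (\cite{GPS}, Section~4). Once suitably shifted, they are t-exact for the perverse t-structure (\cite{KS}, Section~10.3).

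They are therefore corepresented by compact objects $T$ which generate $\K$, and for which $R\Hom(T,-)$ is t-exact. Left t-exactness shows that each $T$ lies in perverse degrees $\leq 0$. Right t-exactness then gives $\Hom(T,T'[i])=0$ for $i>0$. We let $\T$ consist of the summands of finite sums of these objects.

Let $S$ be a simple $\T$-module. Each $S(T)$ is zero or a simple module over the finite $A$-algebra $\End(T)$, so it is finite dimensional. Stalks are also corepresented by objects of $\K$. Hence a $\T$-module with finite dimensional values has finite dimensional stalks, and is a constructible perverse sheaf. So $S\in\cP$. The same remark shows that subobjects of an element of $\cP$ are constructible, so elements of $\cP$ are simple in the heart.\qed

\vspace{.1in}

Fix $\m$ as in Section~4.3, and let $\cP_\m\subset\cP$ be the set of sheaves with this Langlands parameter. By (\ref{E:bc}) and Lemma~\ref{L:pull}, the summands of the objects $\widehat{T}$ form a silting subcategory $\widehat{\T}$ of $\hK$, to which Section~3 applies.

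The $\widehat{\T}$-modules killed by $\m$ are the same as the $\T$-modules killed by $\m$. Thus the indecomposable objects $Q_\bP$ of $\widehat{\T}$, and the simple objects $S_\bP\in\mathrm{Ind}\,\hK$, are indexed by $\bP\in\cP_\m$.

The right adjoint $\mathrm{Ind}\,\hK\to\mathcal{C}$ of base change is t-exact, commutes with $V\otimes-$, and sends $S_\bP$ to $\bP$. For $E\in\K$ and $\bP,\bP'\in\cP_\m$ we deduce
\begin{align}
m^i_\bP(\widehat{E})&=\dim\Hom(E,\bP[-i]),\label{E:m1}\\
m^{-i}_{\bP'}(V^*\otimes Q_\bP)&=\dim\Hom(Q_\bP,V\otimes S_{\bP'}[i])=n^i_V(\bP',\bP).\label{E:m2}
\end{align}
Hecke functors are $A$-linear, so all summands of $V\star\bP'$ are shifts of elements of $\cP_\m$.

\vspace{.1in}

\paragraph{\textbf{5.2. The Lefschetz bound.}} For $\bP\in\cP$, let $O_\bP$ be the smallest orbit $O$ such that $\Hom^*(E,\bP)\neq 0$ for some $E\in\K_{\leq O}$. The next lemma is the key to the proof.

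\begin{lem}\label{L:key}
If $n^i_V(\bP',\bP)\neq 0$, then $|i|\leq a_{\leq O_\bP}(V)$.
\end{lem}

\noindent
\textit{Proof.} Put $k=|i|$. By (HL) there are maps
$$\alpha:\bP[k]\to V\star\bP',\qquad\beta:V\star\bP'[2k]\to\bP[k]$$
with $\beta\circ\eta^k\circ\alpha=Id$. Consider the functor $\Theta=V\star V^*\star-[2k]$. Let $s:Id\to\Theta$ be the unit of adjunction followed by $\eta^k$. Let $\alpha':V^*\star\bP[k]\to\bP'$ be adjoint to $\alpha$. The naturality of $\eta$ gives
$$\beta\circ(V\star\alpha')[2k]\circ s_{\bP[k]}=\beta\circ\eta^k\circ\alpha=Id.$$
So $s$ is a split monomorphism on $\bP[k]$. The same is then true of
$$s^{(n)}=\Theta^{n-1}(s)\circ\cdots\circ\Theta(s)\circ s:Id\to\Theta^n.$$

Choose $E\in\K_{\leq O_\bP}$ and a nonzero map $\gamma:E\to\bP[k]$. We have
$$\Theta^n(\gamma)\circ s^{(n)}_E=s^{(n)}_{\bP[k]}\circ\gamma\neq 0.$$
Hence $\Hom(E,(V\otimes V^*)^{\otimes n}\otimes E[2kn])\neq 0$ for all $n$. Lemma~\ref{L:degree} gives $2kn\leq 2n\,a_{\leq O_\bP}(V)+C$, and we let $n$ tend to infinity.\qed

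\vspace{.1in}

By (\ref{E:m2}), the lemma says that
\begin{equation}\label{E:ampl}
\text{the terms of }V\otimes Q_\bP\text{ lie in degrees }|i|\leq a_{\leq O_\bP}(V).
\end{equation}

\begin{prop}\label{P:filt}
The category $\hK_{\leq O}$ is generated by the $Q_\bP$ with $O_\bP\leq O$.
\end{prop}

\noindent
\textit{Proof.} If $E\in\K_{\leq O}$, then by (\ref{E:m1}) only these $Q_\bP$ occur in the terms of $\widehat{E}$. In view of Lemma~\ref{L:pull}, it remains to show that $Q_\bP\in\hK_{\leq O_\bP}$.

Put $a=a_{O_\bP}(V_\circ)=a_{\leq O_\bP}(V_\circ)$. By (\ref{E:ampl}) and Lemma~\ref{L:silt} i), the object $V_\circ\otimes Q_\bP$ has no nonzero endomorphism of degree greater than $2a$. The action of $\xi$ on $V_\circ$ defines an endomorphism $\theta$ of degree two, so $\theta^{a+1}=0$.

On the cohomology of the fibre at a point $(u,\xi)$, the map $\theta$ acts as $\xi\otimes 1$. Hence $\xi^{a+1}V_\circ=0$ at every point of the support of $Q_\bP$. We conclude by (\ref{E:NO}).\qed

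\vspace{.1in}

\paragraph{\textbf{5.3. Comparison of two silting subcategories.}} Fix $O$. We need a supply of representations for which (\ref{E:ampl}) is sharp.

\begin{lem}\label{L:V}
Let $\psi\in\Psi_O$, and let $\rho$ be an irreducible representation of $Z_\psi$. There exists $V\in\Rep\,\G$ such that, with $a=a_O(V)$, we have $a_{\leq O}(V)=a$ and $\rho\subset V_{-a}$.
\end{lem}

\noindent
\textit{Proof.} As $R$-modules we always have $V_{-j}\simeq V_j$, so we may work with top eigenspaces. Take $h$ dominant, and let $\check{M}\supset R$ be its centralizer. The representation $\rho$ occurs in an irreducible $\check{M}$-module, say of highest weight $\nu$.

The character $\chi=\det\g_{>0}$ of $\check{M}$ is positive on the simple coroots outside $\check{M}$. Its square is trivial on $R$, since each $\g_j$ is a self-dual $R$-module. For large $n$ the weight $\nu+2n\chi$ is dominant. The top eigenspace of $V'=V(\nu+2n\chi)$ is the irreducible $\check{M}$-module with this highest weight, so it contains $\rho$.

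As an $R$-module, the top eigenspace of $V_\circ$ is the endomorphism algebra of that of $V(\lambda)$. So it contains a nonzero invariant vector, and the top eigenspace of $V=V'\otimes V_\circ^{\otimes n'}$ still contains $\rho$. For large $n'$ we have $a_{O'}(V)<a_O(V)$ for all $O'<O$.\qed

\vspace{.1in}

By Proposition~\ref{P:filt} and Lemma~\ref{L:silt} iii), the $Q_\bP$ with $O_\bP=O$ are the distinct indecomposable objects of a silting subcategory of $\hK_O$. By Proposition~\ref{P:stratum}, $\hK_O$ is the direct sum of the subcategories $\hK_\psi$ generated by the $E_{\psi,\rho}$ with $\psi$ fixed. Each of these $Q_\bP$ therefore lies in a single $\hK_\psi$.

\begin{prop}\label{P:comp}
For each $\psi\in\Psi_O$ there is an integer $c_\psi$ such that the $Q_\bP$ lying in $\hK_\psi$ are exactly the objects $E_{\psi,\rho}[-c_\psi]$.
\end{prop}

\noindent
\textit{Proof.} Let $Q$ and $Q'$ be two of these $Q_\bP$, possibly equal. Let $\tau$ be the lowest nonzero cohomology of $\Omega_\psi(Q)$, in degree $c$. Let $\tau'$ be the highest nonzero cohomology of $\Omega_\psi(Q')$, in degree $c'$. By Lemma~\ref{L:V} we can choose $V$ with
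$$a=a_O(V)=a_{\leq O}(V),\qquad\Hom_{Z_\psi}(V_{-a}\otimes\tau,\tau')\neq 0.$$
By (\ref{E:omega}), the lowest cohomology of $\Omega_\psi(V\otimes Q)$ is $V_{-a}\otimes\tau$, in degree $c-a$. Lemma~\ref{L:silt} i) and ii), applied to $\T_O$, give
$$\Hom_{\hK_O}(V\otimes Q,Q'[c'-c+a])\neq 0.$$

Now use the other silting subcategory. By (\ref{E:ampl}), the terms of $V\otimes Q$ lie in degrees $\geq -a$. Hence $\Hom_{\hK_O}(V\otimes Q,Q'[k])=0$ for $k>a$. It follows that $c'\leq c$.

This holds for all pairs $(Q,Q')$, so all the complexes $\Omega_\psi(Q)$ are concentrated in one and the same degree $c_\psi$. By Lemma~\ref{L:silt} ii), each $Q$ lies in $\T_O[-c_\psi]$. Being indecomposable, it is some $E_{\psi,\rho}[-c_\psi]$. Since the objects $Q$ generate $\hK_\psi$, every $\rho$ occurs in some $\Omega_\psi(Q)$.\qed

\vspace{.1in}

\paragraph{\textbf{5.4. End of the proof.}} Let $\bP_{\psi,\rho}$ be the sheaf $\bP\in\cP_\m$ with $O_\bP=O_\psi$ for which $Q_\bP\simeq E_{\psi,\rho}[-c_\psi]$ in $\hK_{O_\psi}$. As $\m$ and $O$ vary, Proposition~\ref{P:comp} shows that this is a bijection. It satisfies i) by construction.

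We prove ii). Let $\bP=\bP_{\psi,\rho}$ and $\bP'=\bP_{\psi',\rho'}$ belong to $\cP_\m$. Since $V^*\otimes Q_\bP\in\hK_{\leq O_\bP}$, formula (\ref{E:m2}) and Proposition~\ref{P:filt} give $n^i_V(\bP',\bP)=0$ if $O_\bP<O_{\bP'}$.

If $O_\bP=O_{\bP'}$, we compute (\ref{E:m2}) in $\hK_{O_\bP}$. We apply Lemma~\ref{L:silt} ii) to the functor $\bigoplus_\psi\Omega_\psi[c_\psi]$. By (\ref{E:omega}) we obtain
\begin{equation}\label{E:hecke}
n^i_V(\bP',\bP)=\delta_{\psi,\psi'}\,[(V^*)_{-i}\otimes\rho:\rho']=\delta_{\psi,\psi'}\,[V_i\otimes\rho':\rho].
\end{equation}
This is ii), with the order $<$ in place of $\prec$.

The top eigenspace of $V\otimes V^*$ contains the trivial representation of $Z_\psi$. So (\ref{E:hecke}) gives
\begin{equation}\label{E:afunction}
2a_{O_\bP}(V)=\max\{i\;|\;n^i_{V\otimes V^*}(\bP,\bP)\neq 0\}.
\end{equation}
In particular, $O_\bP$ does not depend on the weight $\lambda$ chosen in Section~4.2. Suppose that $\bP$ occurs in $V\star\bP'$ and that $O_\bP\neq O_{\bP'}$. Then $\langle\lambda,h_{O_\bP}\rangle>\langle\lambda,h_{O_{\bP'}}\rangle$ for all dominant $\lambda$ outside finitely many hyperplanes. Hence $O_\bP\succ O_{\bP'}$, and ii) is proved.\qed

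\vspace{.1in}

\paragraph{\textbf{Remark.}} The parameter $\psi$ is canonically attached to $\bP$. Its orbit is given by (\ref{E:afunction}), and it is the only parameter with this orbit for which $y_\psi\in\supp(Q_\bP)$. The representation $\rho$ is the cohomology of $\Omega_\psi(Q_\bP)$. Another choice of $J$ in Lemma~\ref{L:quad} twists all the $\rho$ by one character of $Z_\psi$. If $O_\psi$ is even, there is no choice to make.

\vspace{.2in}

\section{Proof of Theorem~\ref{T:A} $iii)$}

\paragraph{\textbf{6.1.}} Let $\mathcal{E}$ be the set of spherical Eisenstein sheaves. Let $V[\nu']$ denote the weight spaces of $V$. By \cite{BG}, Section~2.1, with a suitable sign convention for $\nu$, the Hecke transform of $\Eis^\nu$ at a moving point of $X$ is
\begin{equation}\label{E:BG}
\bigoplus_{\nu'}V[\nu']\otimes\Eis^{\nu+\nu'}\boxtimes\,\C_X.
\end{equation}
This is constant along $X$, so $\Eis^\nu$ is nilpotent by \cite{A1}, Theorem~14.4.3. Thus $\mathcal{E}\subset\cP$, and $\mathcal{E}$ is stable under taking summands of Hecke transforms.

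For $\gamma\in\pi_1$, the function $\sigma\mapsto\mathrm{tr}(\sigma(\gamma),V)$ acts on a sheaf $\mathcal{F}$ by the composite
$$\mathcal{F}\to V^*\star V\star\mathcal{F}\stackrel{\gamma}{\to}V^*\star V\star\mathcal{F}\to\mathcal{F},$$
where $\gamma$ is the monodromy of $V\star\mathcal{F}$. By (\ref{E:BG}), it acts on $\Eis^\nu$ by $\dim V$. So the elements of $\mathcal{E}$ have trivial Langlands parameter.

\vspace{.1in}

\paragraph{\textbf{6.2.}} Let $\m$ now be the ideal of the trivial homomorphism. Each $\Psi_O$ then consists of one parameter $\psi$, with $Z_\psi=R$. Let $O$ be the smallest of the orbits $O_\bP$ with $\bP\in\mathcal{E}$. We claim that $O=\{0\}$.

For an irreducible representation $\rho$ of $R$, form the series
$$F_\rho=\sum_{\nu,i}\,[\pH^i(\Eis^\nu):\bP_{\psi,\rho}]\,v^iz^\nu.$$
The degrees of the line subsheaves of a fixed vector bundle are bounded above. Hence the $\nu$ for which a given $G$-bundle lies in the support of $\Eis^\nu$ belong to a translate of a fixed strictly convex cone. So $F_\rho$ lies in the ring of series over $\Z[v^{\pm 1}]$ which are supported on finitely many translates of this cone. That ring is an integral domain.

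We compute the multiplicity of $\bP_{\psi,\rho}$ in $V\star\Eis^\nu$ in two ways. Using (\ref{E:BG}) on one side, and (\ref{E:hecke}) with the minimality of $O$ on the other, we get
$$\mathrm{tr}(z^{-1},V)\,F_\rho=\sum_{j,\rho'}v^j\,[V_j\otimes\rho':\rho]\,F_{\rho'}.$$
The sum is finite. Extend this identity $\Z[v^{\pm 1}]$-linearly in $V$, and apply it to $\sum_k(-v^{-2})^k\Lambda^k\g$. The graded $R$-character of this element is $y\mapsto\det(1-v^{-2}\mathrm{Ad}(v^hy))$.

If $e\neq 0$ this character vanishes, since $\mathrm{Ad}(v^hy)e=v^2e$. We would then have $\det(1-v^{-2}\mathrm{Ad}\,z^{-1})F_\rho=0$, and so $F_\rho=0$ for all $\rho$. This contradicts the choice of $O$, and proves the claim.

\vspace{.1in}

\paragraph{\textbf{6.3.}} For $O=\{0\}$ we have $Z_\psi=\G$. By (\ref{E:hecke}), the set $\mathcal{E}$ therefore contains every $\bP_0\in\cP_\m$ with $O_{\bP_0}=\{0\}$.

Let $\bP\in\cP_\m$ be arbitrary. Let $E$ be the tensor product of $Q_\bP$ with the Koszul complex of the equation $\xi=0$. It is an iterated cone of shifts of the objects $\Lambda^k\g^*\otimes Q_\bP$. Its support is $\supp(Q_\bP)\cap\{\xi=0\}$, which is nonempty because $\supp(Q_\bP)$ is closed and conical.

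By Proposition~\ref{P:filt}, some $Q_{\bP_0}$ with $O_{\bP_0}=\{0\}$ occurs in the terms of $E$. It then occurs in the terms of some $\Lambda^k\g^*\otimes Q_\bP$. By (\ref{E:m2}), a shift of $\bP$ is a summand of $\Lambda^k\g\star\bP_0$. Hence $\bP\in\mathcal{E}$, which completes the proof of Theorem~\ref{T:A}.\qed

\vspace{.2in}

\section{Proof of Theorem~\ref{T:B}}

\paragraph{\textbf{7.1. Traces of Frobenius.}} We return to the setting of Section~2.4. For a small dg category $\mathcal{D}$ with an endofunctor $\Phi$, let $HH_0(\mathcal{D})$ be the Hochschild homology in degree zero of the bimodule $R\Hom(-,\Phi-)$. It is the degree zero part of the categorical trace of $\Phi$ on $\mathrm{Ind}\,\mathcal{D}$. It is Morita invariant, and functorial for functors commuting with $\Phi$. An object $M$ with a map $M\to\Phi M$ has a class $[M]\in HH_0(\mathcal{D})$, which is additive in exact triangles of such pairs.

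If $\mathcal{D}$ consists of constructible complexes on a stack, the stalk functors at the $\Fq$-points induce a map $\mathrm{LT}$ from $HH_0(\mathcal{D})$ to functions. It sends $[M]$ to the trace function of $M$.

Let $\mathcal{C}^c$ be the category of compact objects among the ind-constructible nilpotent sheaves on $\Bun_G$. We use the following theorem.

\vspace{.05in}

\noindent
\textbf{(Tr)} \textit{The objects of $\mathcal{C}^c$ are constructible, and $\mathrm{LT}$ is an isomorphism from $HH_0(\mathcal{C}^c)$ onto the space of finitely supported functions on $\Bun_G(\Fq)$.}

\vspace{.05in}

The first assertion is \cite{A1}, Conjecture~14.1.8, which is proved in \cite{GR2}. Given the first, the second is proved in \cite{A2}, using the comparison of local terms in \cite{GV}.

\vspace{.1in}

\paragraph{\textbf{7.2. A computation by weights.}} Let $j:\U\to\Bun_G$ be admissible. Adding a level structure along a large divisor gives a torsor $\varpi:S\to\U$ under a connected affine group $H$ over $\Fq$, where $S$ is a scheme of finite type.

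Let $\mathcal{D}_\U$ be the category of bounded constructible nilpotent complexes on $\U$. It is generated by its simple perverse sheaves. The intermediate extension of such a sheaf is a quotient of $\pH^0j_!$, so it is nilpotent. Hence these simple sheaves are exactly the nonzero restrictions of elements of $\cP$.

\begin{prop}\label{P:HH}
The classes $[j^*\bP]$ with $\bP\in\cP^\Phi_\U$ form a basis of $HH_0(\mathcal{D}_\U)$.
\end{prop}

\noindent
\textit{Proof.} We may replace $\mathcal{D}_\U$ by the full dg subcategory $\mathcal{A}$ on representatives of the simple perverse sheaves. Let $\overline{\mathcal{A}}$ denote its complexes of morphisms modulo the multiples of the identities. They have cohomology in degrees $\geq 1$. The normalized Hochschild complex has an exhaustive filtration $F_0\subset F_1\subset\cdots$ by length, with
$$\mathrm{gr}_n=\bigoplus_{P_0,\ldots,P_n}\overline{\mathcal{A}}(P_0,P_1)[1]\otimes\cdots\otimes\overline{\mathcal{A}}(P_{n-1},P_n)[1]\otimes R\Hom(P_n,\Phi P_0).$$
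Each $\mathrm{gr}_n$ has cohomology in degrees $\geq 0$. So $H^0(F_{n-1})\to H^0(F_n)$ is injective, and its cokernel embeds in the kernel of $\partial:H^0(\mathrm{gr}_n)\to H^1(\mathrm{gr}_{n-1})$. The space $H^0(F_0)=\bigoplus_P\Hom(P,\Phi P)$ has the required basis. It remains to show that $\partial$ is injective for $n\geq 1$.

The space $H^0(\mathrm{gr}_n)$ is
$$C_n=\bigoplus_{P_0,\ldots,P_{n-1}}\Ext^1(P_0,P_1)\otimes\cdots\otimes\Ext^1(P_{n-1},\Phi P_0).$$
It does not depend on the choice of representatives, since scalar automorphisms of the $P_i$ act trivially on it. The same space is a direct summand of $H^1(\mathrm{gr}_{n-1})$, namely the part in which the last factor has degree one. Only the two outer face maps contribute to this component of $\partial$. It is therefore equal to $\pm Id\pm t$, where
$$t(a_1\otimes\cdots\otimes a_n)=a_2\otimes\cdots\otimes a_n\otimes\Phi(a_1).$$

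Suppose that $\partial c=0$. Then $tc=\pm c$. As $t^n=\Phi$, we get $\Phi^2c=c$. Only finitely many simple sheaves are involved in $c$, and $\Phi^2$ permutes them. So there is a $k>0$ such that $\Phi^k$ fixes $c$ and each of these sheaves.

By Lafforgue's purity theorem (\cite{Laf}, VII.7, and \cite{De}), applied on $S$, each of these sheaves $P_i$ has a Weil structure over $\mathbb{F}_{q^k}$ which is pure of weight zero. We give $\Phi P_0$ the structure transported from $P_0$, which also has weight zero. Then $\Phi^k$ acts on each summand of $C_n$ involved in $c$ as the tensor product of the Frobenius operators on the groups $\Ext^1$, or as its inverse.

These groups embed in the corresponding groups on $S$, since $H$ is connected. So they have weights $\geq 1$, by \cite{BBD}, 5.1.15. Hence $1$ is not an eigenvalue of $\Phi^k$ on these summands, and $c=0$.\qed

\vspace{.1in}

\paragraph{\textbf{7.3. End of the proof.}} By (Tr), the composite
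$$HH_0(\mathcal{C}^c)\stackrel{j^*}{\longrightarrow}HH_0(\mathcal{D}_\U)\stackrel{\mathrm{LT}}{\longrightarrow}\{\text{functions on }\U(\Fq)\}$$
is onto. Proposition~\ref{P:HH} then shows that the functions $\mathbf{b}_\bP$ span the target.

For $\bP\in\cP^\Phi_\U$, put $M_\bP=j_!\varpi_!\varpi^*j^*\bP$, with its Weil structure. Since $H$ is connected, the sheaves $R^i\varpi_!\qlb$ are constant. So $j^*M_\bP$ is an iterated extension of the Weil complexes $j^*\bP\otimes H^i_c(H,\qlb)[-i]$. In particular $M_\bP$ is nilpotent, because $\U$ is admissible. It is also compact, being the $!$-direct image of a constructible complex on a scheme.

Thus $M_\bP\in\mathcal{C}^c$. By additivity and the Lefschetz formula for $H$, we have
$$j^*[M_\bP]=|H(\Fq)|\cdot[j^*\bP].$$
By Proposition~\ref{P:HH}, the classes $[M_\bP]$ are linearly independent in $HH_0(\mathcal{C}^c)$. By (Tr), so are their trace functions. These are the functions $|H(\Fq)|\,\mathbf{b}_\bP$ on $\U(\Fq)$, extended by zero. This proves i).

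If $\U\subset\U'$ are admissible, restriction sends each element of the basis for $\U'$ to the corresponding element of the basis for $\U$, or to zero. Passing to the inverse limit gives the first assertion of ii). Passing to the direct limit of the dual spaces gives the second.\qed

\vspace{.1in}

\paragraph{\textbf{Remarks.}} i) Normalize the sheaves in $\cP^\Phi$ and the Hecke kernels to have weight zero, and take $x\in X(\Fq)$. By the decomposition theorem, the coefficient of $\mathbf{b}_\bP$ in the Hecke transform of $\mathbf{b}_{\bP'}$ is
$$\sum_i(-1)^i\,\mathrm{tr}\big(\mathrm{Frob},\Hom(\bP,\pH^i(V\star\bP'))\big),$$
and the $i$th space is pure of weight $i$. This is the form which positivity takes for our basis.

ii) The inclusion $\cP^\Phi\subset\cP^{\Phi^n}$ gives a base change for extensions of the constant field. The basis over $\Fq$ is canonically indexed by the Galois-stable members of the basis over $\mathbb{F}_{q^n}$.

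\vspace{.2in}

\section{Examples}

\paragraph{\textbf{8.1. The projective line.}} We work over $\C$ again. On $X=\mathbb{P}^1$ every Higgs field is nilpotent and automorphism groups of bundles are connected. So $\cP$ consists of the intersection complexes of the closures of the points of $\Bun_G$, and it is indexed by the dominant weights of $\G$.

Since $\pi_1$ is trivial, Theorem~\ref{T:A} matches dominant weights with pairs formed by a nilpotent orbit and an irreducible representation of its reductive centralizer. We have not compared this bijection with that of \cite{Be}. By Theorem~\ref{T:A} iii), the same pairs index the spherical Eisenstein sheaves in every genus.

\vspace{.1in}

\paragraph{\textbf{8.2. Vector bundles.}} For $G=GL_n$, an Arthur parameter is a sum
$$\psi=\bigoplus_k(\sigma_k\boxtimes\mathrm{Sym}^{r_k-1}\C^2)^{\oplus m_k},$$
where the $\sigma_k$ are irreducible local systems and the pairs $(\sigma_k,r_k)$ are distinct. Then $Z_\psi=\prod_kGL_{m_k}$. An irreducible representation of $GL_m$ is given by a multiset of $m$ integers.

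Hence $\cP$ is indexed by the finite multisets of triples $(\sigma,r,d)$ such that $\sum r\cdot\mathrm{rank}\,\sigma=n$, where $\sigma$ is an irreducible local system, $r\geq 1$ and $d\in\Z$. The spherical Eisenstein sheaves are indexed by the multisets of pairs $(r,d)$ with $\sum r=n$. For an elliptic curve, this is the set of convex lattice paths which appears in \cite{S2} and \cite{He}. There it comes from Atiyah's classification of vector bundles. Theorem~\ref{T:A} shows that the same index set serves for every curve.

\begin{thebibliography}{BCHN}
\small

\bibitem[AH]{AH} P. Achar, W. Hardesty, \emph{Silting complexes of coherent sheaves and the Humphreys conjecture}, Duke Math. J. \textbf{173} (2024).

\bibitem[AI]{AI} T. Aihara, O. Iyama, \emph{Silting mutation in triangulated categories}, J. London Math. Soc. \textbf{85} (2012).

\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. \textbf{21} (2015).

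\bibitem[A1]{A1} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[A2]{A2} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, \emph{Coherent Springer theory and the categorical Deligne-Langlands correspondence}, Invent. Math. \textbf{235} (2024).

\bibitem[Be]{Be} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory \textbf{7} (2003).

\bibitem[Bo]{Bo} M. Bondarko, \emph{Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory \textbf{6} (2010).

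\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002).

\bibitem[De]{De} P. Deligne, \emph{Finitude de l'extension de $\mathbb{Q}$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012).

\bibitem[EP]{EP} A. Efimov, L. Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory \textbf{9} (2015).

\bibitem[FR]{FR} J. F{\ae}rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fr]{Fr} E. Frenkel, \emph{Gauge theory and Langlands duality}, Ast\'erisque \textbf{332} (2010).

\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

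\bibitem[GR1]{GR1} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture, I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[GR2]{GR2} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[GV]{GV} D. Gaitsgory, Y. Varshavsky, \emph{Local terms for the categorical trace}, Adv. Math. (2025).

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. \textbf{199} (2024).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[He]{He} L. Hennecart, \emph{Perverse sheaves with nilpotent singular support on the stack of coherent sheaves on an elliptic curve}, arXiv:2101.03813.

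\bibitem[Hi]{Hi} Y. Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau-Ginzburg models}, Compos. Math. \textbf{153} (2017).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer (1990).

\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Lau]{Lau} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. \textbf{54} (1987).

\bibitem[L1]{L1} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser (1993).

\bibitem[L2]{L2} G. Lusztig, \emph{Cells in affine Weyl groups, IV}, J. Fac. Sci. Univ. Tokyo \textbf{36} (1989).

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. \textbf{185} (2007).

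\bibitem[NY]{NY} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. \textbf{232} (2019).

\bibitem[Ri]{Ri} R. Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. \textbf{57} (1988).

\bibitem[S1]{S1} O. Schiffmann, \emph{Canonical bases of loop algebras via Quot schemes, I}, arXiv preprint (2004).

\bibitem[S2]{S2} O. Schiffmann, \emph{Canonical bases and moduli spaces of sheaves on curves}, Invent. Math. \textbf{165} (2006); \emph{On the Hall algebra of an elliptic curve, II}, Duke Math. J. \textbf{161} (2012).

\bibitem[To]{To} Y. Toda, \emph{Categorical Donaldson-Thomas theory for local surfaces}, Lecture Notes in Math. \textbf{2350}, Springer (2024).

\bibitem[Vi]{Vi} E. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory \textbf{6} (1996).

\bibitem[Yu]{Yu} J. Yuan, \emph{Eisenstein sheaves, Hall categories, and canonical bases}, arXiv:2612.17021.

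\end{thebibliography}

\end{document}
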